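\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}

\title[Supercongruences and automorphic forms]{Two-term supercongruences and automorphic forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

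\begin{abstract}
We classify the $p$-adic solutions of Zagier's Ap\'ery-like recurrence which have good reduction and satisfy a two-term supercongruence. For each prime $p\geq5$ and each position of the singular points over $\F_p$, there are exactly $p$ of them. They are in bijection with the cusp forms on $\mathrm{PGL}_2$ over $\F_p(t)$ whose conductor is the singular divisor.
\end{abstract}

\maketitle

\section{Introduction}

Work of Beukers \cite{beukers85} and Coster \cite{coster} showed that the Ap\'ery numbers
\begin{equation*}
  A(n)=\sum_{k=0}^n\binom nk^2\binom{n+k}k^2
\end{equation*}
satisfy far stronger congruences than formal groups predict. In particular, one has the \textit{two-term supercongruence}
\begin{equation*}
  A(mp^r)\equiv A(mp^{r-1})\pmod{p^{3r}}
\end{equation*}
for primes $p\geq5$, where the expected modulus is $p^r$.

The same phenomenon occurs for solutions of the recurrence
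\begin{equation}\label{eq:rec}
  (n+1)^2u(n+1)=(an^2+an+b)u(n)-cn^2u(n-1),
\end{equation}
with $u(-1)=0$ and $u(0)=1$, which was studied by Beukers \cite{beukers02} and Zagier \cite{zagier}. A computer search for integral solutions led Zagier to six \textit{sporadic} triples $(a,b,c)$, listed in Table~\ref{tbl}, and to the following conjecture.

\begin{conjecture}[Zagier]\label{conj}
If $u(n)$ is an integer for all $n$ and $c(a^2-4c)\neq0$, then $\sum u(n)t^n$ has a modular parametrization.
\end{conjecture}

Nine further sporadic sequences solve a recurrence with cubic coefficients \cite{avsz}, \cite{cooper}. Osburn, Sahu and Straub \cite{oss} proved two-term supercongruences for several of these, observed that all fifteen sequences appear to satisfy one, and asked for a general framework. The cases they left open were settled by Gorodetsky \cite{gor1}, \cite{gor2}, Straub \cite{straub}, and Alinquant and Osburn \cite{ao}. These proofs start from a binomial sum or a constant term formula for the individual sequence. They do not say which recurrences have solutions with a supercongruence.

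The aim of this paper is to answer that question for \eqref{eq:rec} at primes of good reduction. The answer is a $p$-adic counterpart of Conjecture~\ref{conj}, in which automorphic forms over $\F_p(t)$ take the place of modular forms.

Fix a prime $p\geq5$ and integers $a_0$, $c_0$ with $p\nmid c_0(a_0^2-4c_0)$. Let $\Zb$ be the ring of integers of $\Qb$. We call a triple $x=(a,b,c)\in\Zb^3$ \textit{admissible} if $a\equiv a_0$ and $c\equiv c_0$ modulo $p\Zb$; no condition is put on $b$. We call $x$ \textit{supercongruent} if the solution of \eqref{eq:rec} takes values in $\Zb$ and
\begin{equation}\label{eq:sc}
  u(mp^r)\equiv u(mp^{r-1})\pmod{p^{2r}}
\end{equation}
for all integers $m,r\geq1$.

Let $D$ be the divisor of degree four on $\PP^1_{\F_p}$ formed by $0$, $\infty$ and the zeros of $1-a_0t+c_0t^2$. Let $\mathcal A(D)$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_2$ over $\F_p(t)$, with coefficients in $\Qb$ and conductor $D$, taken up to twist by the unramified quadratic character. Finally, put
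\begin{equation*}
  N_p(a,b,c)=p!^2\,u(p)\in\Z[a,b,c].
\end{equation*}
This polynomial is monic of degree $p$ in $b$. Our main result is the following.

\begin{theorem}\label{thm:main}
There are exactly $p$ admissible supercongruent triples $x_i=(a_i,b_i,c_i)$, $1\leq i\leq p$, and they are in natural bijection with $\mathcal A(D)$. The class attached to a triple contains a representation $\pi$ whose Hecke eigenvalues at the points $\tau\in\F_p$ outside $D$ satisfy
\begin{equation}\label{eq:hecke}
  a_\tau(\pi)\equiv\sum_{n=0}^{p-1}u(n)\tau^n\pmod p.
\end{equation}
Moreover, as polynomials in $B$,
\begin{equation}\label{eq:prod}
  \prod_{i=1}^p(B-b_i)\equiv N_p(a_0,B,c_0)\pmod p.
\end{equation}
\end{theorem}

The bijection passes through the differential equation of $\sum u(n)t^n$. In Section~\ref{sec:proof} we attach to $x$ a connection $V_x$ and a renormalized Frobenius pull-back $F(x)$. An isomorphism $V_x\cong F(x)$ is a Frobenius structure on this differential equation, for the map $t\mapsto t^p$, with value $\mathrm{diag}(p,1)$ at $t=0$.

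\begin{theorem}\label{thm:equiv}
For an admissible triple $x$, the following are equivalent.
\begin{enumerate}
\item[(i)] All $u(n)$ lie in $\Zb$ and, for $m=1,2,3,4$, the quotient $(u(mp^r)-u(mp^{r-1}))/p^r$ tends to $0$ as $r\to\infty$.
\item[(ii)] The triple $x$ is supercongruent.
\item[(iii)] $V_x\cong F(x)$.
\end{enumerate}
\end{theorem}

The same condition accounts for the exponent $3r$ in the cubic case.

\begin{theorem}\label{thm:three}
Let $p\geq7$ and let $(a,b,c)$ be admissible and supercongruent. Then the solution of
\begin{equation}\label{eq:rec3}
  (n+1)^3s(n+1)=(2n+1)(an^2+an+a-2b)s(n)-(a^2-4c)n^3s(n-1),
\end{equation}
with $s(-1)=0$ and $s(0)=1$, takes values in $\Zb$ and satisfies, for all $m,r\geq1$,
\begin{equation*}
  s(mp^r)\equiv s(mp^{r-1})\pmod{p^{3r}}.
\end{equation*}
\end{theorem}

By Theorem~\ref{thm:main}, supercongruences are rigid. At most $p(p-1)^2$ integer triples with $p\nmid c(a^2-4c)$ are supercongruent at the single prime $p$. On the other hand, every cusp form in $\mathcal A(D)$ produces a $p$-adic sequence with a supercongruence, and Example~\ref{eg:five} shows that new sequences appear already over $\Z_5$. We do not prove Conjecture~\ref{conj}, even for sequences with supercongruences; see Section~\ref{sec:concl}.

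The closest earlier work is Mochizuki's theory of canonical lifts of curves \cite{mochizuki}; see also \cite{lsyz}. The pull-back $F(x)$, which goes back to Faltings \cite{faltings}, and the deformation theory in Lemmas~\ref{lem:def}--\ref{lem:descent} are adapted from there. In that language, (iii) says that $\PP^1$ with the four singular points is a canonical lift. We make no ordinarity assumption, which is the reason for allowing ramified coefficients. The role of $N_p$ modulo $p$ is known from work of Dwork \cite{dwork} and Beukers \cite{beukers02}, and the cusp forms in $\mathcal A(D)$ were studied by Kontsevich \cite{kontsevich}. The idea of deducing divisibility of coefficients from a Frobenius structure is used in \cite{ksv} and \cite{bv}. For supercongruences of another type, which come from canonical lifts of the fibres of a family, see \cite{cvh} and \cite{fu}.

Theorems~\ref{thm:main} and \ref{thm:equiv} are proved in Section~\ref{sec:proof}. Section~\ref{sec:three} adapts the argument to prove Theorem~\ref{thm:three} and contains an example. Section~\ref{sec:concl} discusses what remains open.

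\section{Proof of Theorems \ref{thm:main} and \ref{thm:equiv}}\label{sec:proof}

In this section $R$ is a noetherian, $p$-adically complete $\Z_p$-algebra without $p$-torsion, and admissible triples are taken in $R^3$. We work on the $p$-adic completion of $\PP^1_R$ and write $\theta=t\,d/dt$, also for its action through a connection. For an admissible $x$, let $\Delta=1-at+ct^2$. The points $0$, $\infty$ and the zeros of $\Delta$ form a divisor lifting $D$, which we again call $D$. Let $\Omega\cong\OO(2)$ be the sheaf of differentials with logarithmic poles along $D$, and let $T$ be its dual. We write $\Fr$ for the $R$-linear map $t\mapsto t^p$ modulo $p$.

A \textit{framed connection} is a rank two bundle with a logarithmic connection along $D$, which has trivial determinant and residues of trace and determinant zero, together with a basis $e_0,f_0$ of its fibre at $0$ such that the residue there sends $e_0$ to $f_0$. Isomorphisms must respect this basis. The same definition applies over $R/p^n$. We write $N$ for the residue at any point of $D$. Over $R$, a framed connection has a unique horizontal functional with values in $R[1/p][[t]]$ which sends $(e_0,f_0)$ to $(1,0)$ at $t=0$. We call it the \textit{solution}.

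Let $V_x$ have the basis $e,f$ on the affine line and the basis $e_\infty=te$, $f_\infty=(f+\Delta e)/t$ near $\infty$, with
\begin{equation}\label{eq:V}
  \theta e=\frac f\Delta,\qquad \theta f=t(b-ct)e,\qquad
  \theta e_\infty=\frac{t^2}{\Delta}f_\infty,\qquad
  \theta f_\infty=\frac{bt-1}{t^2}e_\infty .
\end{equation}
It is framed by $e,f$. By \eqref{eq:rec}, its solution sends $e$ and $f$ to
\begin{equation*}
  y=\sum_{n\geq0}u(n)t^n\qquad\text{and}\qquad z=\Delta\,\theta y.
\end{equation*}
The sections $e$ and $e_\infty$ span a subbundle $\Fil\cong\OO(1)$ with quotient $\OO(-1)$, and the connection induces an isomorphism
\begin{equation}\label{eq:KS}
  \Fil\longrightarrow(V_x/\Fil)\otimes\Omega.
\end{equation}

We next recall the crystalline pull-back; see \cite[\S II]{faltings}. Cover $\PP^1$ by the formal open sets $U=\{\Delta\not\equiv0\}\cup\{\infty\}$ and $U'=\mathbb G_m$, which do not depend on $x$. Let $x'$ be a second admissible triple, with polynomial $\Delta'$, and let $k\in\{1,p\}$. Put $\varphi_0(t)=t^k$. By Hensel's lemma there is a map $\varphi_1\colon U'\to U'$ with $\varphi_1(t)\equiv t^k$ modulo $p$ such that $\Delta'(\varphi_1(t))$ is a unit times $\Delta(t)^k$. Write $\varphi_0(t)=\varphi_1(t)\exp(p\eta)$ with $\eta\in\OO(U')$. Given a logarithmic connection $V'$ along the divisor of $x'$, we glue $\varphi_0^*V'$ on $U$ to $\varphi_1^*V'$ on $U'$ by Taylor's formula
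\begin{equation}\label{eq:taylor}
  v^{\varphi_0}=\sum_{j\geq0}\frac{p^j\eta^j}{j!}(\theta^jv)^{\varphi_1}.
\end{equation}
The result is a logarithmic connection along the divisor of $x$. Up to canonical isomorphism, the construction is independent of $\varphi_1$ and compatible with composition.

The case $k=1$ identifies the framed connections for all admissible triples, and we use this identification without comment. For $k=p$ we denote the result by $\varphi^*V'$ and define
\begin{equation*}
  F(x')=\varphi^*(\Fil+pV_{x'})\subset\varphi^*V_{x'}.
\end{equation*}
This subsheaf is preserved by the connection and by \eqref{eq:taylor}. It is a framed connection with basis $E=e^\varphi$, $G=pf^\varphi$ away from $\infty$. On $U$,
\begin{equation}\label{eq:F}
  \theta E=\frac{G}{\Delta'(t^p)},\qquad \theta G=p^2t^p(b'-c't^p)E .
\end{equation}
Its solution sends $E$ and $G$ to $y'(t^p)$ and $pz'(t^p)$. Here and below, primes on $a,b,c,\Delta,y,z$ refer to the triple $x'$.

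If $(a,c)$ is changed by $p^n(\alpha,\gamma)$, with $n\geq1$, then modulo $p^{n+1}$ the divisor is moved by $t\mapsto t(1+p^ng)$, where $g\,\theta\Delta\equiv\alpha t-\gamma t^2$ modulo $(p,\Delta)$. We call $g\theta$ the \textit{displacement} of $(\alpha,\gamma)$. Taking its \v Cech class gives an isomorphism
\begin{equation}\label{eq:disp}
  (R/p)^2\longrightarrow H^1(\PP^1_{R/p},T(-0))=(R/p)[t]/(\Delta),
\end{equation}
where $(-0)$ indicates sections vanishing at $t=0$.

\begin{lemma}\label{lem:def}
Let $x$ be admissible, let $n\geq1$, and let $W$ be a framed connection over $R/p^n$ with $W\cong V_x$ modulo $p$.
\begin{enumerate}
\item[(a)] The only automorphism of $W$ is the identity. The lifts of $W$ to $R/p^{n+1}$ form a torsor under a free $R/p$-module $\HH$ of rank three, which depends only on $V_x$ modulo $p$ and commutes with base change.
\item[(b)] We have $W\cong V_{\tilde x}$ modulo $p^n$ for an admissible $\tilde x$, which is unique modulo $p^n$.
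\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the bundle of trace zero endomorphisms of $V_x/p$. Lifts and their automorphisms are governed by the complex $\mathfrak g(-0)\to\mathfrak g^1$. Here $\mathfrak g^1\subset\mathfrak g\otimes\Omega$ consists of the forms whose residue $M$ is zero at $0$ and satisfies $\mathrm{tr}(MN)=0$ on the rest of $D$.

The filtration of $\mathfrak g$ defined by $\Fil$ has graded pieces $T$, $\OO$, $\Omega$. By \eqref{eq:KS}, all graded terms of the complex cancel except $T(-0)\cong\OO(-3)$ in degree $0$ and $\Omega^{\otimes2}(-D)\cong\OO$ in degree $1$. Hence the hypercohomology vanishes in degrees $0$ and $2$, and in degree $1$ it is an extension
\begin{equation*}
  0\longrightarrow H^0(\OO)\longrightarrow\HH\longrightarrow H^1(T(-0))\longrightarrow0 .
\end{equation*}
This proves (a).

Now $e$ is the only global section of $V_x/p$ with values $e_0$ at $0$ and $0$ at $\infty$. So $V_x/p$ determines $b$ modulo $p$, which is (b) for $n=1$. Changing a triple by $p^n(\alpha,\beta,\gamma)$ defines a linear map $(R/p)^3\to\HH$. By \eqref{eq:V}, it sends $(0,1,0)$ to a generator of $H^0(\OO)$. By \eqref{eq:taylor} with $k=1$, its projection to $H^1(T(-0))$ is \eqref{eq:disp}, up to sign. The map is therefore bijective, and (b) follows by induction.
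\end{proof}

Modulo $p$, the connection $F(x')$ is an extension
\begin{equation}\label{eq:ext}
  0\longrightarrow\OO(-p\infty)\longrightarrow F(x')/p\longrightarrow\OO(p\infty)\longrightarrow0,
\end{equation}
in which the outer terms carry the connection $d$ and are generated on the affine line by $G$ and $E$. The homomorphisms from the quotient to the subbundle form the sheaf $\Fr^*T$. Thus a vector field $\xi=g\theta$ gives a horizontal nilpotent endomorphism $\Fr^*\xi$, which sends $E$ to $(g/\Delta)(t^p)\,G$.

\begin{lemma}\label{lem:var}
Modulo $p^n$, the connection $F(x')$ depends only on $(a',c')$ modulo $p^{n+1}$ and on $b'$ modulo $p^{\max(n-2,0)}$. Suppose that $(a',c')$ is changed by $p^{n+1}(\alpha,\gamma)$, with $n\geq0$ and displacement $\xi$. Then, modulo $p^{n+1}$, the restrictions of $F(x')$ to $U$ and $U'$ are unchanged, and the gluing map is multiplied by $1-p^n\Fr^*\xi$.
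\end{lemma}

\begin{proof}
In the basis $E,G$, the parameter $b'$ occurs only with a factor $p^2$. For the connection this is seen as in \eqref{eq:F}. For \eqref{eq:taylor} it holds because $p\geq5$ and because the coefficients of $f$ in $\theta e$, $\theta^2e$ and $\theta f$ do not involve $b'$.

After the change in $(a',c')$ we may replace $\varphi_1$, modulo $p^{n+2}$, by its composite with $t\mapsto t(1+p^{n+1}g)$. Since $p^{-1}\varphi_1^*$ preserves integrality of logarithmic forms, the connection matrices do not change modulo $p^{n+1}$. The function $\eta$ changes by $-p^ng(t^p)$. Modulo $p^{n+1}$, this affects only the term $j=1$ of \eqref{eq:taylor} for $v=e$.
\end{proof}

The next lemma shows that the integrality of a single term produces a Frobenius antecedent of the same shape.

\begin{lemma}\label{lem:descent}
If $x$ is admissible and $u(p)\in R$, then $V_x\cong F(x')$ for a unique admissible $x'$. The classes of $(a'-a_0)/p$ and $(c'-c_0)/p$ in $R/p$ lie in the $\F_p$-subalgebra generated by $b$.
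\end{lemma}

\begin{proof}
We first work modulo $p$. Since $N_p(x)\equiv0$, the polynomial $H=\sum_{n<p}u(n)t^n$ solves the differential equation of $y$. It defines a horizontal functional $\sigma$ and a horizontal section $\mu$ of its kernel by
\begin{equation*}
  \sigma(e)=H,\qquad\sigma(f)=\Delta\,\theta H,\qquad \mu=Hf-(\Delta\,\theta H)e.
\end{equation*}
Consider any residue field of $R/p$. The order of vanishing of $H$ is $0$ or $1$ modulo $p$ at a point outside $D$, and $0$ modulo $p$ at a zero of $\Delta$. Its degree is $-1$ modulo $p$. As $\deg H<p$, it follows that $\sigma$ maps $V_x/p$ onto $\OO(p\infty)$. So $V_x/p$ is also an extension of the form \eqref{eq:ext}.

Such extensions are classified by the logarithmic de Rham complex of $\Fr^*T$. By Cartier's isomorphism, its cohomology sheaves are $T$ and $T\otimes\Omega=\OO$. The local class of an extension is thus a constant. This constant can be read from the residue at $0$, and it is $1$ both for $V_x/p$ and for every $F(x')/p$. The two extensions are therefore isomorphic on $U'$, and also on $U$, where we can correct by a multiple of $\Fr^*\theta$ so as to respect the framings. They differ by a class in $H^1(T(-0))$. By \eqref{eq:disp} and Lemma~\ref{lem:var}, this class vanishes for exactly one $(a',c')$ modulo $p^2$. Its vanishing is also necessary for $V_x/p\cong F(x')/p$, because the subbundle in \eqref{eq:ext} is the kernel of the $p$-curvature. The whole construction descends to the subalgebra generated by $b$, which gives the last assertion.

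Let $\kappa\colon(R/p)^2\to\HH$ send $(\alpha,\gamma)$ to the class of the \v Cech cocycle $\Fr^*\xi$, where $\xi$ is the displacement. We claim that $\kappa$ is injective over every residue field, and hence split injective. Indeed, suppose that $\Fr^*\xi=g_1-g_2$, where $g_1$ and $g_2$ are horizontal sections of $\mathfrak g(-0)$ on $U$ and $U'$. They commute with the $p$-curvature, which is nilpotent and nonzero, so they lie in $\Fr^*T$. Being horizontal, they come from sections of $T(-0)$. Thus the class of $\xi$ is zero.

Next, suppose that a class in $\HH$ is represented on $U$ by the form $M\,dt/t$, so that $M(0)=0$. Let $\nu$ of this class be the coefficient of $t^p$ in $\sigma(M\mu)$. This is well defined, since $\sigma((\theta g)\mu)=\theta(\sigma(g\mu))$ has no term $t^p$. Clearly $\nu\kappa=0$. By \eqref{eq:F}, changing $b'$ by $p^{n-2}\beta$, with $n\geq2$, changes $F(x')$ modulo $p^{n+1}$ by a class with $\nu=\beta$. So $\nu$ is surjective and, as $\HH$ has rank three,
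\begin{equation}\label{eq:ker}
  \ker\nu=\operatorname{im}\kappa.
\end{equation}

Now suppose that $V_x\cong F(x')$ modulo $p^n$, and let $o\in\HH$ be their difference modulo $p^{n+1}$. If $n\geq2$, we arrange $\nu(o)=0$ by changing $b'$ by a multiple of $p^{n-2}$.

If $n=1$, then $\nu(o)=0$ holds automatically. To see this, write the two connections on $U$ as $\theta$ and $\theta+pM$. Their solutions $\sigma_1$, $\sigma_2$ are integral modulo $t^{p+1}$, because $u(p)\in R$. Let $\mu_2$ be the section corresponding to $\sigma_2$ under the determinant pairing. Modulo $(p,t^{p+1})$, both solutions are multiples of $\sigma$, and so $\sigma_1(\mu_2)\equiv0$. We also have
\begin{equation*}
  \theta(\sigma_1(\mu_2))\equiv-p\,\sigma_1(M\mu_2)\equiv-p\,\sigma(M\mu)\pmod{p^2,\,t^{p+1}}.
\end{equation*}
Comparing coefficients of $t^p$ gives $\nu(o)=0$.

In both cases, \eqref{eq:ker} and Lemma~\ref{lem:var} allow us to remove $o$ by changing $(a',c')$ by a multiple of $p^{n+1}$. The corrections converge to the required $x'$. Each correction is unique modulo the next power of $p$, so $x'$ is unique.
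\end{proof}

The exponent $2r$ comes from two applications of the following integration lemma.

\begin{lemma}\label{lem:int}
Let $V$ be $V_x$ or $V_x/p^n$. Suppose that $v\in V(U)$, $v'\in V(U')$ and $W\in V(U\cap U')$ satisfy $v-v'=\theta W$, and that the values of $v$ at $0$ and $\infty$ lie in the image of $N$. Then there are unique $w\in V(U)$ and $w'\in V(U')$ with $\theta w=v$ and $w-w'=W$.
\end{lemma}

\begin{proof}
Consider the complex $V\to V^1$, where $V^1\subset V\otimes\Omega$ consists of the forms whose residues lie in the image of $N$. The triple $(v\,dt/t,\,v'\,dt/t,\,W)$ is a $1$-cocycle for it. By \eqref{eq:KS}, the graded terms of the complex cancel except $V/\Fil$ in degree $0$ and $\Fil\otimes\Omega(-D)$ in degree $1$. Both are isomorphic to $\OO(-1)$, so all hypercohomology vanishes.
\end{proof}

\begin{lemma}\label{lem:key}
If $V_x\cong F(x')$, then there are $P,Q\in R[[t]]$ such that
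\begin{equation}\label{eq:key}
  y(t)=y'(t^p)+\theta^2\bigl(P(t)\,y'(t^p)+Q(t)\,pz'(t^p)\bigr).
\end{equation}
If also $V_{\tilde x}\cong F(\tilde x')$ and $\tilde x'\equiv x'$ modulo $p^{n+1}$, then $\tilde x\equiv x$ modulo $p^n$, and the two pairs $(P,Q)$ can be chosen congruent modulo $p^n$.
\end{lemma}

\begin{proof}
Identify $V=V_x$ with $F(x')$. Let $v$ be the section $e$ of $V_{x'}$ and put, for $i=0,1,2$,
\begin{equation}\label{eq:W}
  W_i=\sum_{j\geq0}\frac{p^j\eta^{i+j}}{(i+j)!}(\theta^jv)^{\varphi_1},\qquad
  S_i=(1-\theta\eta)\frac{\eta^i}{i!}\,v^{\varphi_1}.
\end{equation}
Then $S_i\in V(U')$. Since $p\geq5$, we have $p^j/(i+j)!\in p\Z_p$ for $j\geq1$, so that $W_i\in V(U\cap U')$. By \eqref{eq:taylor}, $W_0=v^{\varphi_0}$ extends to $U$. The rule $\theta(w^{\varphi_1})=p(1-\theta\eta)(\theta w)^{\varphi_1}$ gives
\begin{equation}\label{eq:Wrec}
  W_i=\theta W_{i+1}+S_i\qquad(i=0,1).
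\end{equation}

Now let $e$ denote the section of $V_x$. The difference $e-W_0$ vanishes at $0$, because the framings agree, and at $\infty$, where both terms vanish. We have $(e-W_0)-(e-S_0)=-\theta W_1$. So Lemma~\ref{lem:int} gives $w_1\in V(U)$ and $w_1'\in V(U')$ with $\theta w_1=e-W_0$ and $w_1-w_1'=-W_1$.

The values of $w_1$ at $0$ and $\infty$ lie in $\ker N=\operatorname{im}N$, and
\begin{equation*}
  w_1-(w_1'-S_1)=-\theta W_2.
\end{equation*}
A second application of Lemma~\ref{lem:int} gives $w_2\in V(U)$ with $\theta^2w_2=e-W_0$. Writing $w_2=PE+QG$ and applying the solution, we obtain \eqref{eq:key}.

For the second assertion, we may assume that $n\geq1$. Lemmas~\ref{lem:var} and \ref{lem:def} show that $\tilde x\equiv x$ modulo $p^n$. Then $\tilde\Delta^p\equiv\Delta^p$ modulo $p^{n+1}$, so the two maps $\varphi_1$ can be chosen congruent modulo $p^{n+1}$. The sections \eqref{eq:W} now agree modulo $p^n$. So do the two identifications, by Lemma~\ref{lem:def}(a), and the two sections $w_2$, by the uniqueness in Lemma~\ref{lem:int}.
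\end{proof}

Until the last step of this section, $R$ is the ring of integers of a sufficiently large finite extension $K$ of $\Q_p$, with uniformizer $\varpi$.

\begin{lemma}\label{lem:four}
If the sequences of two admissible triples agree modulo $p^k$ for $1\leq n\leq4$, then the triples agree modulo $p^k$.
\end{lemma}

\begin{proof}
We have $b=u(1)$. By \eqref{eq:rec}, the differences $\alpha$ and $\gamma$ of the other two parameters satisfy
\begin{equation*}
  \alpha(n+1)u(n)\equiv\gamma\,nu(n-1)\pmod{p^k}\qquad(n=1,2,3).
\end{equation*}
It suffices to show that this linear system has rank two modulo $\varpi$. If it does not, then $(n+1)u(n)=\lambda^n$ in the residue field for some $\lambda$ and all $n\leq3$. The cases $n=1,2$ of \eqref{eq:rec} become
\begin{equation*}
  12(a\lambda-c)=13\lambda^2,\qquad 24\lambda(a\lambda-c)=25\lambda^3.
\end{equation*}
Hence $\lambda=0$ and $c=0$, a contradiction.
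\end{proof}

An isomorphism $F(x)\to V_x$, multiplied by $p$, extends to a horizontal map
\begin{equation*}
  \Phi_x\colon\varphi^*V_x\longrightarrow V_x
\end{equation*}
of determinant $p$, with $\Phi_x(e_0)=pe_0$ and $\Phi_x(f_0)=f_0$. This makes $V_x\otimes K$ a convergent logarithmic $F$-isocrystal on $(\PP^1_{\F_p},D)$. Let $\mathcal I(D)$ be the set of isomorphism classes of irreducible such objects $(\mathcal E,\Phi)$ over $\Qb$, of rank two, with nilpotent residues and $\det\Phi=p$, where we identify $\Phi$ with $-\Phi$.

\begin{lemma}\label{lem:iso}
The map $x\mapsto(V_x\otimes\Qb,\Phi_x)$ is a bijection from the admissible triples in $\Zb^3$ with $V_x\cong F(x)$ onto $\mathcal I(D)$.
\end{lemma}

\begin{proof}
We begin with two remarks. First, a horizontal line subbundle of $\mathcal E$ has zero residues and is therefore trivial. So $(\mathcal E,\Phi)$ is irreducible if and only if $\mathcal E$ has no nonzero horizontal global section. This holds for $V_x$, whose global sections lie in $\Fil$.

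Secondly, suppose that $\overline V\cong\OO(1)\oplus\OO(-1)$ is a connection over $R/\varpi$ with nilpotent residues, in which $\OO(1)$ is not horizontal. A horizontal line subbundle then has negative degree. As its residues vanish, this degree is divisible by $p$. Hence
\begin{equation}\label{eq:deg}
  \text{every horizontal line subbundle of $\overline V$ has degree at most $-p$.}
\end{equation}

To prove injectivity, suppose that $x$ and $\tilde x$ have the same image. The eigenvalues at $0$ show that no sign intervenes. An isomorphism $g$ of the two $F$-isocrystals can then be scaled so as to respect the framings, and so $\det g=1$. If $g$ were not integral, a multiple $\varpi^kg$ would reduce to a horizontal map of rank one. Its image, being a quotient of $V_x/\varpi$, would have degree at least $-1$, contrary to \eqref{eq:deg}. Thus $V_x\cong V_{\tilde x}$, and $x=\tilde x$ by Lemma~\ref{lem:def}.

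To prove surjectivity, let $(\mathcal E,\Phi)$ be given over $K$. Take any lattice in $\mathcal E$ at the Gauss point. Pulling back by $t\mapsto t^p$ multiplies the matrix of $\theta$ by $p$, so a high power of $\Phi$ produces a $\theta$-stable lattice. It defines a reflexive, hence locally free, model $V$ of $\mathcal E$ on $\PP^1_R$ with a logarithmic connection.

By Langton's argument \cite{langton}, we may assume that $\overline V=V/\varpi$ has no horizontal line subbundle of positive degree. Indeed, if there is one, replace $V$ by its preimage. Should the process continue forever, each new subbundle would map nontrivially to the previous one. These maps would eventually be isomorphisms, and the limit would be a horizontal line subbundle of $\mathcal E$.

Write $\overline V\cong\OO(d)\oplus\OO(-d)$ with $d\geq0$. Suppose that $d=0$. Then all iterated pull-backs $(\varphi^*)^nV$ are trivial bundles, and they are models of $\mathcal E$ with residues divisible by $p^n$. So the four residue matrices $N_i$ of $\mathcal E$ satisfy $\mathrm{tr}(N_iN_j)=0$. Being nilpotent, they have a common kernel, which gives a horizontal section. This is excluded.

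Therefore $d\geq1$, and $L=\OO(d)$ is not horizontal. The nonzero map $L\to(\overline V/L)\otimes\Omega$ shows that $d=1$, and it is an isomorphism. In particular, $N$ is nonzero modulo $\varpi$, and its kernel at $0$ differs from the fibre of $L$.

Scale $\Phi$ so that it maps $\varphi^*V$ into $V$ and is nonzero modulo $\varpi$. Its reduction kills $\Fr^*L=\OO(p)$ and induces a horizontal injection $\OO(-p)\to\overline V$. By \eqref{eq:deg}, this injection vanishes nowhere. At $t=0$ we have $N\Phi=p\Phi N$. So $\Phi$ acts on $\ker N$ by a scalar, which is a unit by what we have just shown, and on the quotient by $p$ times that scalar. Dividing by this unit, we recover the original $\Phi$ up to sign. We frame $V$ by a primitive eigenvector $e_0$ for the eigenvalue $p$ and by $f_0=Ne_0$.

The kernel of $\Phi$ modulo $p$ is a horizontal line subbundle of $\Fr^*(V/p)$. By Cartier descent, it equals $\Fr^*\mathcal L$ for a subbundle $\mathcal L\cong\OO(1)$ of $V/p$ lifting $L$. Let $e$ be the section of $\mathcal L$ with values $e_0$ at $0$ and $0$ at $\infty$, and put $f=\Delta\,\theta e$. Then $e,f$ is a basis on the affine line, and $te,(f+\Delta e)/t$ is a basis near $\infty$. Hence $e\wedge f$ is constant, and so $\theta f=qe$ for some function $q$. As the residues have determinant zero, $q$ is a polynomial with $q(0)=0$ and $\deg(q+c_0t^2)\leq1$. Thus $V/p$ has the form \eqref{eq:V}.

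By Lemma~\ref{lem:def}, $V\cong V_x$ for an admissible $x$, and $\Fil$ reduces to $\mathcal L$ modulo $p$. So $\Phi/p$ maps $F(x)$ into $V_x$. It respects the framings and has determinant one, and is therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
If $V_x\cong F(x')$, then comparing solutions gives
\begin{equation}\label{eq:matrix}
  \begin{pmatrix}y(t)\\ z(t)\end{pmatrix}=M(t)\begin{pmatrix}y'(t^p)\\ pz'(t^p)\end{pmatrix},
  \qquad M\in\mathrm{SL}_2(R[[t]]).
\end{equation}
Assume (iii). Then \eqref{eq:matrix} with $x'=x$ shows by induction that all $u(n)$ lie in $R$. The coefficient of $t^{mp^r}$ in \eqref{eq:key} now gives \eqref{eq:sc}. So (iii) implies (ii), which clearly implies (i).

Assume (i). By Lemma~\ref{lem:descent} and \eqref{eq:matrix}, there are admissible triples $x_0=x,x_1,x_2,\dots$ with $V_{x_i}\cong F(x_{i+1})$, and their series $y_i$ all lie in $R[[t]]$. We must show that $x_0=x_1$. Put
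\begin{equation*}
  Y_i=y_i-y_{i+1}=\sum_nd_i(n)t^n.
\end{equation*}
Subtracting two instances of \eqref{eq:key}, we get
\begin{equation}\label{eq:diff}
  Y_{i-1}(t)=Y_i(t^p)+\theta^2Z_i(t),\qquad Z_i\in R[[t]].
\end{equation}
If $x_i\equiv x_{i+1}$ modulo $p^{n+1}$ and $Y_i\equiv0$ modulo $(p^{n+1},t^l)$, then Lemma~\ref{lem:key} shows that $x_{i-1}\equiv x_i$ modulo $p^n$. It also shows that we may take $Z_i\equiv0$ modulo $(p^n,t^{pl})$, so that $Y_{i-1}$ lies in this ideal too.

Fix $r$, and suppose that $x_r\equiv x_{r+1}$ modulo $p^k$ for some $k\geq0$. Then $Y_r\equiv0$ modulo $(p^k,t^p)$. Apply the preceding observation successively for $i=r-j$, where $0\leq j<r$. For $m\leq4$, the coefficient of $t^{mp^{j+1}}$ in \eqref{eq:diff} gives
\begin{equation*}
  d_{r-j-1}(mp^{j+1})\equiv d_{r-j}(mp^j)\pmod{p^{2j+2+\max(k-j-1,0)}}.
\end{equation*}
Each of these exponents exceeds $k$, and therefore
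\begin{equation*}
  d_0(mp^r)\equiv d_r(m)\pmod{p^{k+1}}.
\end{equation*}
By Lemma~\ref{lem:four} and induction on $k$, it follows that $x_r\equiv x_{r+1}$ modulo $p^k$ whenever $p^k$ divides $d_0(mp^r)$ for $m=1,2,3,4$. If $k\geq r$, we then have $x_0\equiv x_1$ modulo $p^{k-r}$.

Finally, \eqref{eq:key} for the pair $x_0,x_1$ gives
\begin{equation*}
  d_0(mp^r)\equiv u(mp^r)-u(mp^{r+1})\pmod{p^{2r+2}}.
\end{equation*}
By (i), we can therefore choose $k=k(r)$ with $k-r\to\infty$. Hence $x_0=x_1$, which is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the following known results.
\begin{enumerate}
\item[(1)] Cuspidal representations of $\mathrm{PGL}_2$ over $\F_p(t)$, unramified outside $D$, correspond bijectively to irreducible $\ell$-adic local systems of rank two on $\PP^1-D$ with trivial determinant (Drinfeld; see \cite{lafforgue}). They also correspond bijectively to irreducible overconvergent $F$-isocrystals of rank two with trivial determinant \cite{abe}. After the twist which makes the determinant of Frobenius equal to $p$, traces of Frobenius are Hecke eigenvalues.
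\item[(2)] The isocrystal has unipotent local monodromy along $D$ if and only if the $\ell$-adic local system does \cite[\S2.4]{ked2}. Overconvergent isocrystals with this property form a category equivalent to that of convergent logarithmic isocrystals with nilpotent residues \cite[Theorem 6.4.5]{ked1}.
\item[(3)] The set $\mathcal A(D)$ has exactly $p$ elements \cite[\S7]{df}.
\end{enumerate}
Unipotent local monodromy means that the conductor divides $D$. It then equals $D$, because the $L$-function of a cusp form is a polynomial whose degree is that of the conductor minus four. So (1) and (2) identify $\mathcal I(D)$ with $\mathcal A(D)$. The first assertion now follows from (3), Theorem~\ref{thm:equiv} and Lemma~\ref{lem:iso}.

Modulo $p$, the map $\Phi_x$ kills $e^\varphi$. It sends $f^\varphi$ to the section $\mu=Hf-(\Delta\,\theta H)e$ from the proof of Lemma~\ref{lem:descent}. Its trace at the Teichm\"uller lift of $\tau$ is therefore congruent to $H(\tau)$, which proves \eqref{eq:hecke}.

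To prove \eqref{eq:prod}, we apply Lemma~\ref{lem:descent} to the triple $x=(a_0+p\alpha,b,c_0+p\gamma)$ over the ring
\begin{equation*}
  R=\Z_p\langle\alpha,b,\gamma,\lambda\rangle\big/\bigl(N_p(x)-p!^2\lambda\bigr).
\end{equation*}
This ring has no $p$-torsion, and $u(p)=\lambda$ in it. We obtain $x'=(a_0+p\alpha',b',c_0+p\gamma')$ and put
\begin{equation*}
  \mathbb T=R/(\alpha-\alpha',\,b-b',\,\gamma-\gamma').
\end{equation*}
By the uniqueness in Lemma~\ref{lem:descent}, the $\Zb$-points of $\mathbb T$ are exactly the $p$ admissible supercongruent triples.

Modulo $p$, the elements $\alpha'$ and $\gamma'$ are polynomials in $b$. The coefficient of $t^p$ in \eqref{eq:key} shows that $b'\equiv\lambda$. Therefore
\begin{equation}\label{eq:T}
  \mathbb T/p=\F_p[b]/\bigl(N_p(a_0,b,c_0)\bigr).
\end{equation}
So $\mathbb T$ is finite over $\Z_p$. As it is defined by four equations in four variables, it is also flat, and hence free of rank $p$. Since it has $p$ distinct points, the characteristic polynomial of $b$ on $\mathbb T$ is $\prod(B-b_i)$. Now \eqref{eq:prod} follows from \eqref{eq:T}.
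\end{proof}

\section{The cubic recurrence and an example}\label{sec:three}

The argument of Lemma~\ref{lem:key} also applies to the symmetric square of $V_x$, where an involution allows us to integrate three times.

\begin{proof}[Proof of Theorem \ref{thm:three}]
Put $X=-t/\Delta$ and $\vartheta=X\,d/dX=\Delta\theta/(1-ct^2)$. By \cite[Theorem 4.1]{avsz},
\begin{equation}\label{eq:clausen}
  \sum_{n\geq0}s(n)X^n=\Delta y^2 .
\end{equation}
As $R[[X]]=R[[t]]$, all $s(n)$ lie in $R$. By Theorem~\ref{thm:equiv}, we may identify $\mathcal S=\mathrm{Sym}^2V_x$ with $\mathrm{Sym}^2F(x)$. Let $v=\Delta e^2$.

The involution $\iota(t)=1/(ct)$ fixes $X$. By \eqref{eq:V}, there is an isomorphism $\iota^*V_x\to V_x$ of unframed connections, sending $(e,f)$ to $(e_\infty,-f_\infty/c)$. It is unique up to a scalar, since $V_x$ is irreducible. Hence the induced action on the trace zero endomorphisms of $V_x$, which we identify with $\mathcal S$, commutes with Frobenius. We let $\iota$ act on $\mathcal S$ by the negative of this action. Then $e^2$ is sent to $ct^2e^2$, and $v$ is invariant.

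Form the complex in the proof of Lemma~\ref{lem:int} with $\mathcal S$ in place of $V$. Its surviving graded terms are $T$ in degree $0$ and $\Omega^{\otimes2}(-D)$ in degree $1$. So its only cohomology is in degree $1$, where it is an extension of $H^1(T)$ by the dual line, spanned by $dt^2/(t\Delta)$. This quadratic differential is fixed by $t\mapsto1/(ct)$. With our choice of sign, $\iota$ therefore acts on the cohomology by $-1$, and every invariant $1$-cocycle is the coboundary of a unique invariant cochain.

We now cover $\PP^1$ by $U_0=\PP^1-\{ct^2=1\}$ and $U_1=\PP^1-D$. The map $X$ is \'etale on $U_0$, so there is a unique lift $\varphi_0$ of $\Fr$ on $U_0$ with $X\circ\varphi_0=X^p$. It commutes with $\iota$ and respects $D=X^{-1}\{0,\infty\}$. Since $\varphi_0(t)=t^p(1+O(t))$, it gives the same framing as before. On $U_1$ take $\varphi_1(t)=t^p$, and write $X^p=(X\circ\varphi_1)\exp(p\eta)$ with $\eta\in\OO(U_1)$.

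Define $W_i$ and $S_i$, for $0\leq i\leq3$, by \eqref{eq:W} with $\vartheta$ in place of $\theta$. Then \eqref{eq:Wrec} holds for $i=0,1,2$, and the forms $S_i\,dX/X$ are regular on $U_1$. The section $p^{\min(j,2)}(\vartheta^jv)^{\varphi_1}$ lies in $\mathrm{Sym}^2F(x)$. Since $p\geq7$, the number $p^{\max(j-2,0)}/(j+3)!$ lies in $\Z_p$. Hence $W_i\in\mathcal S(U_0\cap U_1)$. The section $W_0=v^{\varphi_0}$ is invariant, and after averaging over $\iota$ we may assume that all $W_i$ and $S_i$ are invariant.

The difference $v-W_0$ vanishes on $D$: at $0$ by the framing, at $\infty$ by symmetry, and at the zeros of $\Delta$ because both terms do. We can thus proceed as in Lemma~\ref{lem:key}. The first primitive has values in $\ker N$ along $D$, and the second has values in $\ker N^2$. Both kernels are contained in the image of $N$ on $\mathcal S$, so a third integration is possible. We find that $v-v^{\varphi_0}=\vartheta^3w$ with $w\in\mathcal S(U_0)$. Applying the square of the solution and using \eqref{eq:clausen}, we obtain
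\begin{equation*}
  \sum_{n\geq0}s(n)X^n-\sum_{n\geq0}s(n)X^{pn}\in\vartheta^3R[[X]].
\end{equation*}
The coefficient of $X^{mp^r}$ gives the theorem.
\end{proof}

\begin{example}\label{eg:five}
By \eqref{eq:T}, each simple root in $\F_p$ of $N_p(a_0,b,c_0)$ lifts to exactly one admissible supercongruent triple, and this triple lies in $\Z_p^3$. For $p=5$, one computes
\begin{equation*}
  N_5(a,b,c)\equiv(b+2a)(b^2+2ab-c)(b^2+ab+2c)\pmod5 .
\end{equation*}
At $(a_0,c_0)=(0,2)$ this becomes $b(b-1)(b+1)(b^2-2)$. Hence there is a unique triple in $\Z_5^3$, congruent to $(0,1,2)$ modulo $5$, whose sequence lies in $\Z_5$ and satisfies
\begin{equation*}
  u(m5^r)\equiv u(m5^{r-1})\pmod{5^{2r}}.
\end{equation*}
It is not obtained from a sporadic triple by a rescaling $(a,b,c)\mapsto(\lambda a,\lambda b,\lambda^2c)$. Indeed, its invariants $(a/b,c/b^2)$ are $(0,2)$ modulo $5$, and this pair does not occur in Table~\ref{tbl}.
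\end{example}

\section{Concluding remarks}\label{sec:concl}

Table~\ref{tbl} lists Zagier's sporadic triples together with the corresponding solutions of \eqref{eq:rec3}, labelled as in \cite{avsz}. For $p\geq7$, Theorems~\ref{thm:equiv} and \ref{thm:three} show that the congruences modulo $p^{2r}$ and $p^{3r}$ for the two sequences in a row have the same source, namely the isomorphism $V_x\cong F(x)$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|l|c|c|}
\hline
\cite{zagier} & $(a,b,c)$ & $(a,a-2b,a^2-4c)$ & \cite{avsz} & bad primes\\
\hline
\textbf{A} & $(7,2,-8)$ & $(7,3,81)$ & $(\delta)$ & $2,3$\\
\textbf{B} & $(9,3,27)$ & $(9,3,-27)$ & $(\zeta)$ & $3$\\
\textbf{C} & $(10,3,9)$ & $(10,4,64)$ & $(\alpha)$ & $2,3$\\
\textbf{D} & $(11,3,-1)$ & $(11,5,125)$ & $(\eta)$ & $5$\\
\textbf{E} & $(12,4,32)$ & $(12,4,16)$ & $(\epsilon)$ & $2$\\
\textbf{F} & $(17,6,72)$ & $(17,5,1)$ & $(\gamma)$ & $2,3$\\
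\hline
\end{tabular}
\medskip
\caption{\label{tbl}Sporadic solutions of \eqref{eq:rec} and \eqref{eq:rec3}}
\end{table}

Several questions remain. First, Theorem~\ref{thm:main} does not decide which supercongruent triples are rational, or even algebraic over $\Q$. The sporadic triples come from elliptic surfaces, and so their cusp forms have rational Hecke eigenvalues. We expect that a triple can be algebraic only in this case. This is the missing step towards Conjecture~\ref{conj} for sequences with a supercongruence at one good prime.

Secondly, we have not treated the primes $2$ and $3$, the primes dividing $c(a^2-4c)$, or Cooper's three sequences \cite{cooper}. The differential equations of the latter have non-unipotent monodromy at $\infty$, so one expects a classification by cusp forms of another local type at that place.

Finally, the sequences \textbf{A} and \textbf{D} satisfy \eqref{eq:sc} modulo $p^{3r}$ \cite{coster}. It would be interesting to characterize this extra divisibility in terms of the associated cusp form.

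\end{document}
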